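\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Nbd}{\operatorname{Nbd}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Weak reductions, minimal surfaces and Goeritz groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Goeritz group of a Heegaard splitting of a closed orientable irreducible atoroidal $3$-manifold with non-cyclic fundamental group is finitely generated, unless the splitting is twice stabilized or is an amalgamation along an incompressible surface. In particular, it is finitely generated for every genus-$3$ splitting of such a manifold and, in the non-Haken case, for every splitting of genus at most one more than the Heegaard genus. Nothing is assumed about the Hempel distance. The proof combines a description of all the weak reductions of these splittings with a min-max argument.
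\end{abstract}

\maketitle

\section*{Introduction}

Let $(V,W;\Sigma)$ be a genus-$g$ Heegaard splitting of a closed orientable $3$-manifold $M$. Its {\it Goeritz group} $\G=\G(V,W;\Sigma)$ consists of the isotopy classes of orientation-preserving diffeomorphisms of the pair $(M,V)$. As a subgroup of the mapping class group of $\Sigma$, it is the intersection of the two handlebody groups. Minsky asked whether this intersection is finitely generated; see \cite{Gor07}.

The known answers depend on the Hempel distance \cite{Hem01}. Johnson \cite{Joh10} proved that $\G$ is finite when the distance is at least $4$. Iguchi \cite{Igu20} proved that $\G$ is finitely generated for strongly irreducible splittings, those of distance at least $2$, of hyperbolic and spherical manifolds; in \cite{Igu26} this result is stated for all irreducible atoroidal manifolds. His theorem also allows weakly reducible splittings whose disk complexes satisfy a finiteness condition, but he notes that no such example is known.

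Weakly reducible splittings of genus at least $3$ have been treated in special families. Johnson \cite{Joh11} obtained finite generation for the stabilization of a genus-$h$ splitting of distance greater than $2h+2$, and Iguchi \cite{Igu24} obtained finite presentability under the same hypothesis. Cho, Koda and Seo \cite{CKS14} obtained finite generation for the sum of a splitting of distance at least $4$ and the genus-$1$ splitting of $S^2\times S^1$. In genus $3$ there are results for particular manifolds, such as $S^3$ \cite{FS18} and the connected sums of two lens spaces \cite{CZ24}. In this paper we prove a finite generation theorem for weakly reducible splittings of atoroidal manifolds in which distance plays no part.

In Section \ref{sec:weak}, we consider splittings that are neither twice stabilized nor amalgamations along incompressible surfaces. We show that in every weak reduction of such a splitting, one of the two sides is accounted for by a single primitive disk (Proposition \ref{prop:key}). It follows that each component of the graph of weak reductions determines a component of the graph of primitive disks (Proposition \ref{prop:components}).

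In Section \ref{sec:families}, we show that the Goeritz group is generated by finitely many elements and the stabilizers of finitely many components of the graph of weak reductions (Theorem \ref{thm:relative}). Here we adapt the thick isotopy method of Colding, Gabai and Ketover \cite{CGK18}, which Iguchi \cite{Igu20} first applied to Goeritz groups. The change is that our isotopies may pass through surfaces with small compressions on both sides, and along such a stretch we record only a component of the graph of weak reductions.

In Section \ref{sec:goeritz}, we put the two results together. The main result is that the Goeritz group of a splitting as in Section \ref{sec:weak} is finitely generated (Theorem \ref{thm:main}). This covers all genus-$3$ splittings of the manifolds considered, and thus of all closed orientable hyperbolic $3$-manifolds (Corollary \ref{cor:three}). For the non-Haken ones it covers all splittings that are not twice stabilized (Corollary \ref{cor:nonhaken}). It does not answer Minsky's question in full. We make no claim about toroidal manifolds, about amalgamations, or about twice stabilized splittings, among which are the splittings of $S^3$ in Powell's conjecture (see \cite{FS18, Igu26}).

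\vspace{1em}
Everything below is smooth, and $\Nbd(X)$ denotes a regular neighborhood of $X$. Throughout, $M$ is closed, orientable and irreducible, contains no incompressible torus, and is neither $S^3$ nor a lens space. Thus every Heegaard splitting of $M$ has genus at least $2$. By geometrization, $M$ is hyperbolic or is Seifert fibered over the sphere with three singular fibers.

\section{Weak reductions}
\label{sec:weak}

A {\it meridian} of $V$ is an essential simple closed curve in $\Sigma$ that bounds a disk in $V$. A meridian of $V$ and a meridian of $W$ are {\it dual} if they meet transversely in one point, and a meridian is {\it primitive} if it has a dual. A regular neighborhood $b\subset\Sigma$ of a dual pair is a {\it bubble}. Up to isotopy, $b$ contains just one non-separating meridian $D_b$ of $V$ and just one non-separating meridian $E_b$ of $W$. We write $\Sigma/b$ for the splitting obtained by destabilizing along $b$. The splitting is {\it twice stabilized} if it has two disjoint bubbles.

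A {\it system} for $V$ is a finite collection $\D$ of disjoint simple closed curves in $\Sigma$ that bound disks in $V$, at least one of which is essential. We allow parallel and inessential curves. Let $\ncl{\D}$ be the normal closure of $\D$ in $\pi_1(\Sigma)$. It is the kernel of the map to the fundamental group of the compression body determined by $\D$. We use two standard facts about these subgroups (see \cite{BV17}).
\begin{itemize}
\item A strictly increasing chain of subgroups $\ncl{\D}$ is finite.
\item If $D$ is a non-separating curve, the essential simple closed curves in $\ncl{D}$ are $D$ and the boundaries of the once-holed tori containing $D$.
\end{itemize}

A {\it weak reduction} is a pair $(\D,\E)$ of disjoint systems for $V$ and $W$. Let $\Sigma(\D,\E)\subset M$ be the result of compressing $\Sigma$ along both systems. The disks added in the compressions are called {\it scars}. The weak reduction is {\it essential} if some component of $\Sigma(\D,\E)$ of positive genus is incompressible in $M$. This is what we mean by saying that the splitting is an {\it amalgamation along an incompressible surface}.

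The first lemma is the argument of Casson and Gordon \cite{CG87}. We include it because we need to retain the original disks.

\begin{lemma}
\label{lem:maximal}
For every weak reduction $(\D_0,\E_0)$ there is a weak reduction $(\D,\E)$ such that $\ncl{\D_0}\subset\ncl{\D}$, $\ncl{\E_0}\subset\ncl{\E}$, and each component of $\Sigma(\D,\E)$ is a sphere or is incompressible.
\end{lemma}

\begin{proof}
Order weak reductions by inclusion of both normal closures, and take $(\D,\E)$ maximal above $(\D_0,\E_0)$. Suppose that a component of $F=\Sigma(\D,\E)$ is compressible. By an innermost disk argument, $F$ has a compressing disk whose interior misses $F$. By symmetry we may assume that this disk lies in a complementary region of the form $V_0\cup C_0$. Here $V_0$ is a component of $V$ cut along the disks bounded by $\D$, and $C_0$ is a collar of $\partial V_0$ with $2$-handles attached along the curves of $\E$ in $\partial V_0$.

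Cap off the boundary spheres of $V_0\cup C_0$ and apply Haken's lemma for disks \cite[Lemma 1.1]{CG87}, which says that a Heegaard splitting of a manifold with compressible boundary meets some compressing disk in a single curve. We obtain a meridian $\gamma$ of $V_0$ that cobounds an annulus $Y\subset C_0$ with an essential curve of $F$. We keep $\gamma$ off the scars of $\D$, so that it is also a curve in $\Sigma$.

Suppose that $\gamma$ meets $\E$. Remove by cut and paste the circles in which $Y$ meets the disks bounded by $\E$. An outermost arc of intersection in $Y$ then cuts off a subarc $\omega$ of $\gamma$ with both ends on one side of a curve $E\in\E$. Together with an arc of $E$, the arc $\omega$ bounds a disk $Q$ in the surface obtained from $\partial V_0$ by compressing along $\E$. By an isotopy of $\gamma$ in $\partial V_0$ that is fixed near $\E$, arrange that $Q$ contains no scar of $\D$. Then $\partial Q$ cobounds a planar subsurface of $\Sigma$ with copies of curves of $\E$.

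Replace $E$ by the two curves obtained from it by surgery along $\omega$. One of them is $\partial Q$. Hence the new collection is a system for $W$, disjoint from $\D$, with the same normal closure as $\E$ both in $\pi_1(\Sigma)$ and in $\pi_1(\partial V_0)$. In particular the capped-off compression body $C_0$ is unchanged, while $|\gamma\cap\E|$ has dropped by two.

After finitely many such steps $\gamma$ misses $\E$. It bounds a disk in $V$, and it does not lie in $\ncl{\D}$ because it is essential in $\partial V_0$. Thus $(\D\cup\{\gamma\},\E)$ contradicts maximality.
\end{proof}

For the rest of this section we assume the following.
\begin{description}
\item[Condition $(*)$] The splitting is not twice stabilized and has no essential weak reduction.
\end{description}

\begin{proposition}
\label{prop:key}
Let $(\D,\E)$ be a weak reduction. Then $g\geq 3$, and there is a bubble $b$ such that $\ncl{\D}\subset\ncl{D_b}$ or $\ncl{\E}\subset\ncl{E_b}$.
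\end{proposition}

\begin{proof}
By Lemma \ref{lem:maximal} and $(*)$, we may assume that $\Sigma(\D,\E)$ consists of spheres. In each sphere choose a curve $c_i$ that has all the scars of $\D$ on one side and all the scars of $\E$ on the other. Each $c_i$ is a curve in $\Sigma$ bounding disks in both $V$ and $W$. No component of $\Sigma\setminus\bigcup c_i$ contains both a curve of $\D$ and a curve of $\E$.

Extend the $c_i$ to disjoint spheres in $M$, each meeting $\Sigma$ in one curve. These spheres bound balls, and any two of the balls are nested or disjoint since $M\neq S^3$. The part $P$ of $\Sigma$ outside all the balls is one component of $\Sigma\setminus\bigcup c_i$. By symmetry, assume that $P$ contains no curve of $\D$.

By Waldhausen's theorem on splittings of $S^3$ \cite{Wal68}, a maximal ball that meets $\Sigma$ in a surface of genus $k$ contains $k$ disjoint bubbles. So $\Sigma\setminus P$ has total genus at most one. It contains an essential curve of $\D$, and hence consists of one bubble $b$ and some disks. The only meridians of $V$ in $b$ are $D_b$ and $\partial b$, so $\ncl{\D}\subset\ncl{D_b}$. Finally $g\geq3$, because $\Sigma/b$ has genus at least $2$.
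\end{proof}

\begin{corollary}
\label{cor:destab}
For every bubble $b$, the splitting $\Sigma/b$ is strongly irreducible, that is, it has no weak reduction.
\end{corollary}

\begin{proof}
A weak reduction $(\D,\E)$ of $\Sigma/b$ can be placed in $\Sigma\setminus b$. Apply Proposition \ref{prop:key} to $(\D\cup\{D_b\},\,\E\cup\{\partial b\})$. Since $g\geq3$, the primitive curve it provides must be $D_b$ in the first alternative and $E_b$ in the second. But $\pi_1(\Sigma/b)$ is a free factor of both $\pi_1(\Sigma)/\ncl{D_b}$ and $\pi_1(\Sigma)/\ncl{E_b}$, and each of $\D$ and $\E$ contains a curve that is essential in $\Sigma/b$. This is a contradiction.
\end{proof}

We define two bipartite graphs on which $\G$ acts; their definitions do not require $(*)$. The vertices of the {\it graph of weak reductions} $\R$ are the isotopy classes of meridians of $V$ and, as a separate set, those of $W$. A meridian of $V$ is joined to a meridian of $W$ when they have disjoint representatives. The vertices of the {\it graph of primitive disks} $\mathcal P$ are the classes of primitive meridians, and its edges are the dual pairs. Thus the edges of $\mathcal P$ are the isotopy classes of bubbles. Primitive disks were used to study Goeritz groups in genus $2$ by Cho \cite{Cho08}.

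Let $g\geq3$. A meridian $\alpha$ is {\it almost primitive} if it lies in $\ncl{\hat\alpha}$ for a primitive meridian $\hat\alpha$ of the same handlebody. Then either $\alpha=\hat\alpha$, or $\alpha$ bounds a unique once-holed torus and this torus contains $\hat\alpha$. In both cases $\alpha$ determines $\hat\alpha$.

\begin{proposition}
\label{prop:components}
Let $\mathcal C$ be a component of $\R$ that contains an edge. Then $\mathcal C$ has an almost primitive vertex. As $\alpha$ ranges over all such vertices, the curves $\hat\alpha$ lie in a single component $\mathcal P(\mathcal C)$ of $\mathcal P$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:key}, every edge of $\R$ has an almost primitive endpoint. So it suffices to prove the following two statements.

(1) {\it If $\beta$ is not almost primitive, then all its neighbors $\alpha$ have the same $\hat\alpha$.}

Say $\beta$ is a meridian of $W$. Among the systems for $V$ disjoint from $\beta$, choose $\D$ with $\ncl{\D}$ maximal. Let $\alpha$ be a neighbor of $\beta$. Surgery on $\D$ along outermost subdisks of a disk bounded by $\alpha$ makes $\D$ disjoint from $\alpha$. It keeps $\D$ disjoint from $\beta$ and does not decrease $\ncl{\D}$. By maximality, $\alpha\in\ncl{\D}$. Proposition \ref{prop:key}, applied to $(\D,\{\beta\})$, gives $\ncl{\D}\subset\ncl{D_b}$ for some $b$. Hence $\hat\alpha=D_b$ for every neighbor $\alpha$.

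(2) {\it If $\alpha$ and $\beta$ are adjacent and both almost primitive, then $\hat\alpha$ and $\hat\beta$ are dual.}

Let $D=\hat\alpha$ and $E=\hat\beta$ be the meridians of $V$ and of $W$, respectively. Since $\alpha$ and $\beta$ are disjoint and $g\geq3$, either $D$ and $E$ lie in a common once-holed torus or they are disjoint. In the first case, the boundary of this torus bounds disks on both sides, so it splits off a genus-$1$ summand. As $M$ is irreducible and is not a lens space, the summand is $S^3$. Thus $D$ and $E$ are dual.

Suppose that $D$ and $E$ are disjoint. Let $V_1$ be $V$ cut along the disk bounded by $D$. Since $D$ is primitive, our splitting is the stabilization of a splitting $(V_1,W_1;\Sigma_1)$ with $W\subset W_1$. Since $E$ is primitive, attaching a $2$-handle to $V$ along $E$ gives a handlebody. Cut this handlebody along the disk bounded by $D$. We see that attaching a $2$-handle to $V_1$ along $E$ also gives a handlebody. By \cite{Gor87}, a curve with this property meets some meridian of $V_1$ in one point. As $E$ bounds a disk in $W_1$, the splitting $\Sigma_1$ is stabilized. Then $\Sigma$ is twice stabilized, contrary to $(*)$.
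\end{proof}

\section{Families of Heegaard surfaces}
\label{sec:families}

In this section $(V,W;\Sigma)$ is an arbitrary splitting of $M$. We start by choosing a metric.

\begin{lemma}
\label{lem:area}
There are a Riemannian metric on $M$ and a constant $c$ such that every closed connected embedded minimal surface $S$ satisfies $\chi(S)\leq0$ and $\area(S)\leq c\,(1-\chi(S))$.
\end{lemma}

\begin{proof}
For a hyperbolic metric this follows from the Gauss equation and the Gauss--Bonnet theorem.

For a spherical metric, the preimage $\widetilde S\subset S^3$ is connected by Frankel's theorem, and its area is at most $16\pi-4\pi\chi(\widetilde S)$ by \cite{CW83}. If $\chi(S)>0$, then $\pi_1(M)$ acts freely on the $2$-sphere $\widetilde S$ and has order at most two, which we have excluded.

In the remaining case $M$ is Seifert fibered over $X/\Delta$. Here $\Delta$ is an orientation-preserving triangle group and $X$ is the plane of constant curvature $\kappa\in\{-1,0\}$. Fix this metric on the base, and let $m_j$ be the locally homogeneous metric over it whose regular fibers have length $1/j$. Its bundle curvature $\tau_j$ tends to $0$, so the universal covers converge smoothly to $X\times\mathbb R$. If $\kappa=0$, then $\tau_j\neq0$, since $M$ has no incompressible torus. The preimages of the geodesics of $X$ are minimal, so by the maximum principle the universal covers contain no closed minimal surface. Hence $\chi(S)\leq0$ always holds. The Gauss equation for a minimal surface reads
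\[
K=\tau_j^2-(4\tau_j^2-\kappa)\nu^2-\tfrac12|\mathrm{II}|^2,
\]
where $\mathrm{II}$ is the second fundamental form and $\nu$ is the vertical component of the unit normal.

Suppose that no $m_j$ admits a constant $c$. Then for each $j$ there is a minimal surface $S_j$ for $m_j$ with $|\chi(S_j)|/\area(S_j)$ as small as we please. Integrating the Gauss equation, we can arrange that the mean of $|\mathrm{II}|^2$ over $S_j$ tends to $0$ and that the mean of $\nu^2$ is at most $1/3$. The set $P_j=\{\nu^2\leq1/2\}$ then has at least a third of the area. By residual finiteness, we may replace $S_j$ by its preimage in a finite cover of $M$ of injectivity radius at least $j$.

We claim that for each $L$, the infimum over $x\in P_j$ of $\int_{B(x,L)}|\mathrm{II}|^2$ tends to $0$, where the balls are intrinsic. Otherwise it is at least some $\epsilon>0$ along a subsequence. Put $I_j=\int_{S_j}|\mathrm{II}|^2$. A maximal $2L$-separated subset of $P_j$ has $N_j\leq I_j/\epsilon$ points. Let $U_r$ be its $r$-neighborhood, so that $P_j\subset U_{2L}$. The Fiala--Hartman inequality \cite{Har64} gives
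\[
\area(U_R)\leq\pi N_jR^2+\int_0^R\!\!\int_0^s\!\!\int_{U_r}\max(-K,0)\,dr\,ds .
\]
For large $j$ we have $-K\leq2+|\mathrm{II}|^2/2$. By Gronwall's inequality, $\area(U_{2L})\leq C(L)(N_j+I_j)$. The right side is $o(\area(S_j))$, a contradiction. This proves the claim.

Now apply the curvature estimate of Choi and Schoen \cite{CS85} for small total curvature. Lifts of larger and larger intrinsic balls, centered at points of $P_j$, subconverge smoothly to a totally geodesic plane $\Pi\subset X\times\mathbb R$ that is not horizontal. Every element of $\Delta\times\mathbb R$ is a limit of deck transformations. Since the $S_j$ are embedded, no image of $\Pi$ under this group crosses $\Pi$ transversely. If $\kappa=0$, this fails for a rotation in $\Delta$ of order at least $3$. If $\kappa=-1$, then $\Pi$ is the preimage of a geodesic, and the closure of the orbit of this geodesic is a $\Delta$-invariant geodesic lamination. A triangle group preserves no such lamination. Hence some $m_j$ has the required property.
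\end{proof}

Fix this metric. We use the following form of the Simon--Smith min-max theorem.

\begin{theorem}[{\cite[Theorem 2.1]{CGK18}, \cite{Ket19}}]
\label{thm:minmax}
Let $\{S_z\}$ be a smooth family of embedded closed orientable genus-$g$ surfaces in $M$, parametrized by a square. Let $\omega$ be the infimum of $\max_z\area(\psi_z(S_z))$ over the smooth families $\psi_z\in\mathrm{Diff}_0(M)$ that are the identity on the boundary of the square. If $\omega$ exceeds the areas of all the boundary surfaces, then $\omega=\sum n_i\area(F_i)$ for positive integers $n_i$ and closed connected embedded minimal surfaces $F_i$ with
\[
\sum_{F_i\ \mathrm{orientable}}n_ig_i+\frac12\sum_{F_i\ \mathrm{non\text{-}orientable}}n_i(g_i-1)\leq g .
\]
Here $g_i$ is the genus or the number of cross-caps of $F_i$.
\end{theorem}

In this situation Lemma \ref{lem:area} gives $\omega\leq2cg$.

A {\it position} is an embedding $e\colon\Sigma\to M$ that extends to an orientation-preserving diffeomorphism of $M$. Its area is the area of its image. We use $e$ to identify curves in $e(\Sigma)$ with curves in $\Sigma$, and we measure their diameters in $M$. Let $d_V(e)$ and $d_W(e)$ be the infima of the diameters of the meridians of $V$ and of $W$. These are continuous functions of $e$. Let $\delta$ be one hundredth of the injectivity radius of $M$, and let $\G_0$ be the kernel of $\G\to\MCG(M)$.

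\begin{lemma}
\label{lem:square}
There are a constant $A$ and a compact path $\sigma$ of positions with the following property. For each $f$ representing an element of $\G_0$, there is a continuous family of positions, parametrized by a square, such that
\begin{enumerate}
\item all the positions have area at most $A$;
\item the left side is $\sigma$ and the right side is $\sigma\circ f$;
\item $d_V<\delta/4$ on the bottom and $d_W<\delta/4$ on the top.
\end{enumerate}
\end{lemma}

\begin{proof}
There are an isotopy of embeddings $r_t\colon V\to V$, $0<t\leq1$, with $r_1=\mathrm{id}$, a meridian disk $D_0$ and a constant $C$ with these properties: $r_t$ is $C$-Lipschitz, it multiplies areas by at most $Ct$, and $r_t(D_0)$ has diameter at most $Ct$. To see this, model $V$ as a thin cubical neighborhood, with rounded corners, of a graph in the integer lattice of $\mathbb R^3$. In each coordinate, shrink the distance to the nearest integer by the factor $t$ wherever this distance is at most $1/4$, and interpolate elsewhere. At every point of $V$ at least two coordinates are shrunk. Choose a similar isotopy for $W$.

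Let $f_s$ be an isotopy from $f_0=\mathrm{id}$ to $f_1=f$. For $\epsilon\leq t\leq1$, define
\[
e_{s,t}=
\begin{cases}
f_s\circ r_t|_\Sigma & (0\leq s\leq1),\\
r_v\circ f\circ r_u|_\Sigma,\quad u=t^{2-s},\ v=t^{s-1} & (1\leq s\leq2).
\end{cases}
\]
Then $e_{0,t}=r_t$ and $e_{2,t}=r_t\circ f$. Since $uv=t$, the area of $e_{s,t}$ is at most $C_ft$ for a constant $C_f$ depending on the isotopy $f_s$.

We also have $d_V(e_{s,t})\leq C_f\sqrt t$, after enlarging $C_f$. If $s\leq1$ or $u\leq\sqrt t$, the curve $\partial D_0$ shows this. Otherwise $v\leq\sqrt t$. The region between $\Sigma$ and $V'=f(r_u(V))$ is a collar, so a small perturbation of $D_0$ meets $\partial V'$ in some meridian of $V'$. The image of this meridian under $r_v$ has diameter at most $2Cv$.

Make the same construction in $W$, glue the two rectangles along $t=1$, and reparametrize so that the family is smooth. On the sides $s=0,2$ the areas are bounded by a constant $A_0$ independent of $f$. For small $\epsilon$ the same bound holds on the two edges $t=\epsilon$. By Theorem \ref{thm:minmax}, we can change the family in the interior so that all areas are at most $A=\max(A_0,2cg)+1$.

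Finally, fix $t_0$ with $Ct_0<\delta/4$ for both handlebodies, and take $\epsilon<t_0$ with $C_f\sqrt\epsilon<\delta/4$. Regard the parts of the sides with $t\leq t_0$ as belonging to the bottom and the top. What remains of the left side is a path $\sigma$ independent of $f$.
\end{proof}

Call a position {\it thin} if $d_V$ and $d_W$ are both less than $\delta$. Call it {\it thick} if its area is at most $A$ and $d_V$ and $d_W$ are both greater than $\delta/2$. A position may be both, or neither. The next two lemmas refine observations in \cite{CGK18, Igu20}.

\begin{lemma}
\label{lem:sphere}
Let $B\subset M$ be a ball whose boundary is transverse to $S=e(\Sigma)$ and whose interior contains an essential simple closed curve of $S$. Then some component of $S\cap\partial B$ is a meridian of $V$ or $W$.
\end{lemma}

\begin{proof}
Suppose that all the components are inessential in $S$. The complement in $S$ of the disks they bound is connected and contains the given curve, so it lies in $B$. It also carries $\pi_1(M)\neq1$, which is impossible. Now take a component that is innermost in $\partial B$ among the essential ones. It is null-homotopic in one of the handlebodies, so it is a meridian by Dehn's lemma.
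\end{proof}

An edge of $\R$ is {\it $r$-small} for $e$ if it is represented by two disjoint curves of diameter less than $r$.

\begin{lemma}
\label{lem:thin}
A thin position has a $6\delta$-small edge. For any position, all the $7\delta$-small edges lie in one component of $\R$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be meridians of $V$ and $W$ of diameter less than $\delta$. Consider the spheres centered at a point of $\alpha$. Those that meet $\beta$ have radii in an interval of length less than $\delta$. So some sphere with radius in $(\delta,3\delta)$ is transverse to the surface and misses both curves. By Lemma \ref{lem:sphere} it contains a meridian. This meridian forms a $6\delta$-small edge with $\alpha$ or with $\beta$.

Given two $7\delta$-small edges, we find in the same way a sphere with radius in $(7\delta,35\delta)$ that encloses one of the four curves and misses all four. A meridian in this sphere is adjacent to an endpoint of each edge.
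\end{proof}

Thus a thin position $e$ determines a component $\mathcal C(e)$ of $\R$, which is a locally constant function of $e$.

\begin{lemma}
\label{lem:thick}
There is a graph $\mathcal X$ with a $\G$-action that has the following properties.
\begin{enumerate}
\item There are finitely many orbits of edges.
\item Each vertex either has finite stabilizer or is a component of $\R$ containing an edge.
\item Each position $e$ that is thick or thin determines a component $[e]$ of $\mathcal X$. The assignment is locally constant on positions of area at most $A$, and $[e\circ f]=\varphi^{-1}[e]$ when $f$ represents $\varphi\in\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a triangulation $\T$ of $M$ whose simplices have diameter less than $\delta/100$. Fix also a smooth family of diffeomorphisms $h_p$, parametrized by a compact ball of unit measure, such that each $h_p$ moves points by less than $\delta/100$ and each map $p\mapsto h_p(x)$ is a submersion. Small flows along finitely many vector fields spanning $TM$ give such a family. Put $\T_p=h_p(\T)$.

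By the coarea formula there is a constant $C$ such that, for every surface $S$ and every $1$-complex $\Lambda$,
\begin{itemize}
\item the means over $p$ of $|S\cap\T_p^{(1)}|$ and of the length of $S\cap\T_p^{(2)}$ are at most $C\area(S)$;
\item the mean of $|\Lambda\cap\T_p^{(2)}|$ is at most $C$ times the length of $\Lambda$.
\end{itemize}
Let $e$ be thick, and put $S=e(\Sigma)$ and $w=10CA$. Call $p$ {\it good} if $S$ is transverse to $\T_p$ and both $|S\cap\T_p^{(1)}|$ and the length of $S\cap\T_p^{(2)}$ are less than $w$. The good parameters have measure at least $4/5$.

\smallskip
\noindent{\it The graph associated with a good parameter.}
By Lemma \ref{lem:sphere} and thickness, every simple closed curve in $S$ of diameter less than $\delta/5$ is inessential. This applies to the curves in a tetrahedron of $\T_p$. Let $N$ be a regular neighborhood of $S\cap\T_p^{(2)}$ in $S$. All curves of $\partial N$ are inessential, and removing the disks they bound leaves a connected subsurface of genus $g$. This subsurface does not lie in a tetrahedron, so it is a component of $N$. Hence $S\cap\T_p^{(2)}$ has a unique component $\Gamma=\Gamma(e,p)$ that {\it fills} $S$, in the sense that its complement consists of disks. We regard $\Gamma(e,p)$ as an isotopy class of graphs in $\Sigma$. Since it fills, its stabilizer is finite.

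\smallskip
\noindent{\it These graphs form finitely many $\G$-orbits.}
The graph $h_p^{-1}(\Gamma)$ consists of disjoint arcs in the faces of $\T$, with fewer than $w$ endpoints. Up to isotopy preserving every simplex, there are finitely many such graphs. Fix a representative of each, and span its intersection with the boundary of each tetrahedron by disjoint disks in that tetrahedron. This gives finitely many closed {\it model surfaces}.

The graph $\Gamma$ is connected and carries $\pi_1(M)$, so its exterior in $M$ is irreducible. In an irreducible manifold, two families of disjoint disks with the same boundary are isotopic. So $S$ is isotopic, keeping $\Gamma$ fixed, to the surface obtained by spanning $\Gamma$ with disks in the tetrahedra of $\T_p$. Follow this isotopy by $h_p^{-1}$ and a simplex-preserving isotopy. The result is a position $e'$ whose image is a model surface, with $\Gamma$ carried to its graph. Two positions with the same image, and with $V$ on the same side, differ by an element of $\G$. This proves the assertion.

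\smallskip
\noindent{\it For $e$ both thick and thin, the pairs $(\Gamma(e,p),\mathcal C(e))$ form finitely many orbits.}
An essential curve in $S$ meets $\Gamma$. After the isotopy fixing $\Gamma$, each of its points lies in a tetrahedron of $\T_p$ containing one of these intersection points. So the passage from $e$ to $e'$ increases its diameter by at most $\delta/10$. A $6\delta$-small edge for $e$ is therefore $7\delta$-small for $e'$. By Lemma \ref{lem:thin}, the model surface determines the component containing this edge, and the assertion follows.

\smallskip
\noindent{\it The graph $\mathcal X$.}
Its vertices are the graphs $\Gamma(e,p)$ and the components of $\R$ containing an edge. Join $\Gamma(e,p)$ to $\mathcal C(e)$ whenever $e$ is both thick and thin. Join two graphs whenever they have representatives in general position that meet in fewer than $10Cw$ points. A given filling graph is met a bounded number of times by only finitely many isotopy classes of filling graphs with a bounded number of edges. This proves (1) and (2).

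Let $p$ and $p'$ be good for $e$. The parameters $q$ for which $\Gamma(e,p)$ meets $\T_q^{(2)}$ in fewer than $10Cw$ points have measure at least $9/10$, and the same holds for $p'$. So some good $q$ makes $\Gamma(e,q)$ equal or adjacent to each of $\Gamma(e,p)$ and $\Gamma(e,p')$. Thus all vertices associated with $e$ lie in one component $[e]$. Under a small change of $e$, a good parameter stays good and the isotopy class of its graph is unchanged. Since $\mathcal C(e)$ is also locally constant and the construction is equivariant, (3) follows.
\end{proof}

Recall that a group acting on a connected graph with finitely many orbits of edges is generated by finitely many elements and the stabilizers of finitely many vertices.

\begin{theorem}
\label{thm:relative}
The group $\G$ is generated by finitely many elements and the stabilizers of finitely many components of $\R$, each of which contains an edge. In particular, $\G$ is finitely generated if the splitting is strongly irreducible.
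\end{theorem}

\begin{proof}
Consider the positions on $\sigma$ with
\[
\min(d_V,d_W)\geq0.6\,\delta\quad\text{or}\quad\max(d_V,d_W)\leq0.9\,\delta .
\]
They form a compact set, and each of them is thick or thin. So they determine finitely many components of $\mathcal X$. Let $Y$ be a finite set of vertices meeting all of these components.

Let $\varphi\in\G_0$, and take the square given by Lemma \ref{lem:square}. Let $Z_V$ be the union of the bottom and the set $\{d_V\leq0.6\,\delta,\ d_W\geq0.9\,\delta\}$. Let $Z_W$ be the union of the top and the set $\{d_W\leq0.6\,\delta,\ d_V\geq0.9\,\delta\}$. These closed sets are disjoint by Lemma \ref{lem:square}(3). Take a smooth function equal to $0$ on $Z_V$ and to $1$ on $Z_W$. A generic intermediate level set contains an arc from the left side to the right side.

Every position on this arc satisfies one of the two displayed inequalities, so $[e]$ is constant along the arc. Comparing its two ends, we find $y,y'\in Y$ such that $y$ and $\varphi^{-1}y'$ lie in the same component of $\mathcal X$.

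The group $\MCG(M)$ is finite; see \cite{GMT03} for the hyperbolic case and \cite{Sco85, BO91, McC02} for the Seifert case. So $\G_0$ has finite index in $\G$. Fix $y_0\in Y$. Add to $\mathcal X$ the orbits of finitely many edges, joining $y_0$ to the other vertices of $Y$ and to its images under a set of coset representatives of $\G_0$. The component of $y_0$ is now $\G$-invariant and has finitely many orbits of edges. The theorem follows from Lemma \ref{lem:thick}(2).
\end{proof}

\section{Goeritz groups}
\label{sec:goeritz}

It remains to study the stabilizers of the components of $\mathcal P$. We need the following two results.

\begin{theorem}[Li \cite{Li07}]
\label{thm:Li}
A closed orientable irreducible atoroidal $3$-manifold has only finitely many Heegaard splittings of each genus, up to isotopy.
\end{theorem}

\begin{theorem}[Scharlemann \cite{Sch11}]
\label{thm:Sch}
The space of unknotted properly embedded arcs in a handlebody has finitely generated fundamental group.
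\end{theorem}

Scharlemann's theorem plays the same role in Johnson's proof for high distance \cite{Joh11}.

\begin{lemma}
\label{lem:stabilizer}
Assume $(*)$. Then the stabilizer in $\G$ of each component of $\mathcal P$ is finitely generated.
\end{lemma}

\begin{proof}
Let $b$ be a bubble, put $D=D_b$, and let $(V_1,W_1;\Sigma_1)$ be the splitting $\Sigma/b$. Then $V=V_1\cup\Nbd(\tau)$ for an unknotted arc $\tau$ in $W_1$, and $D$ is the meridian of this $1$-handle. Compression along $D$ defines a homomorphism
\[
\Stab(D)\longrightarrow\G(V_1,W_1;\Sigma_1).
\]
It is onto, since each element of the target has a representative that is the identity on a ball containing $b$. The target is finitely generated by Corollary \ref{cor:destab} and Theorem \ref{thm:relative}.

Let $K$ be the kernel. Cut $\Sigma$ along $D$ and collapse the two boundary curves to points. This maps $K$ to the $2$-strand braid group of $\Sigma_1$, and only powers of the Dehn twist about $D$ can map to the identity. No non-trivial power lies in $\G$. Indeed, it takes $E_b$ to a curve having non-zero algebraic intersection with $E_b$, and such a curve is not a meridian of $W$. So $K$ embeds in the braid group.

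An element of $K$ has a representative that preserves $\tau$ and whose restriction to $W_1$ is isotopic to the identity. Its braid is therefore traced by the endpoints of a loop of unknotted arcs in $W_1$. Conversely, by isotopy extension, every such loop gives an element of $K$. Thus $K$ is a quotient of the group in Theorem \ref{thm:Sch}, and $\Stab(D)$ is finitely generated. By symmetry, so is the stabilizer of every vertex of $\mathcal P$.

If $\Sigma/b$ and $\Sigma/b'$ are isotopic as ordered splittings, then by the uniqueness of stabilization some element of $\G$ takes $b$ to $b'$. By Theorem \ref{thm:Li}, $\G$ has finitely many orbits of edges in $\mathcal P$. An element taking one edge of a component to another preserves that component. So the stabilizer of the component acts on it with finitely many orbits of edges and with finitely generated vertex stabilizers. It is therefore finitely generated.
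\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{thm:main}
Let $M$ be a closed orientable irreducible atoroidal $3$-manifold other than $S^3$ and the lens spaces, and let $(V,W;\Sigma)$ be a Heegaard splitting of $M$. If the splitting is neither twice stabilized nor an amalgamation along an incompressible surface, then its Goeritz group is finitely generated.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:relative}, $\G$ is generated by a finite set and the stabilizers of finitely many components $\mathcal C_1,\dots,\mathcal C_n$ of $\R$ that contain edges. The assignment $\mathcal C\mapsto\mathcal P(\mathcal C)$ of Proposition \ref{prop:components} is equivariant, so
\[
\Stab(\mathcal C_i)\subset\Stab(\mathcal P(\mathcal C_i))\subset\G .
\]
The groups in the middle are finitely generated by Lemma \ref{lem:stabilizer}. Together with the finite set, they generate $\G$.
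\end{proof}

The following observation makes the second hypothesis easy to check.

\begin{lemma}
\label{lem:genus}
An incompressible component of $\Sigma(\D,\E)$ of positive genus has genus at most $g-2$.
\end{lemma}

\begin{proof}
Such a component $F$ arises from a component $F_1$ of the surface obtained by compressing $\Sigma$ along $\D$ alone. The surface $F_1$ has genus at most $g-1$ and bounds a handlebody. Suppose that $F$ and $F_1$ have the same genus. Then all curves of $\E$ in $F_1$ are inessential in $F_1$. Since $M$ is irreducible, $F$ is isotopic to $F_1$, and so it is compressible. This is a contradiction.
\end{proof}

Our manifolds have neither incompressible tori nor genus-$1$ splittings. So both hypotheses of Theorem \ref{thm:main} hold automatically in genus $3$.

\begin{corollary}
\label{cor:three}
Let $M$ be as in Theorem \ref{thm:main}; for instance, let $M$ be any closed orientable hyperbolic $3$-manifold. Then every Heegaard splitting of $M$ of genus at most $3$ has finitely generated Goeritz group.
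\end{corollary}

A non-Haken manifold has no essential weak reductions at all, so we also obtain the following.

\begin{corollary}
\label{cor:nonhaken}
Let $M$ be a closed orientable irreducible non-Haken $3$-manifold other than $S^3$ and the lens spaces. Then every Heegaard splitting of $M$ that is not twice stabilized has finitely generated Goeritz group. This includes every splitting of genus at most one more than the Heegaard genus of $M$.
\end{corollary}

Theorem \ref{thm:main} also contains the finite generation theorem of \cite{Joh11}. Suppose that a splitting of genus $h\geq2$ has distance at least $2h-1$. The manifold is then irreducible and atoroidal \cite{Hem01}. It has no incompressible surface of genus less than $h$ by \cite{Har02}, and no Heegaard surface of genus less than $h$ by \cite{ST06}. By Lemma \ref{lem:genus}, Theorem \ref{thm:main} applies to the stabilization of the splitting.

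\end{document}
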